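# Fox's problem on Alexander polynomials of links is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a given integer Laurent polynomial is the multivariable Alexander polynomial of a link in $S^3$. This holds for every sufficiently large fixed number of components, and for polynomials of bounded degree. Fox's 1962 problem of characterizing link polynomials therefore has no effective solution.

## 1. Introduction

An ordered oriented $\mu$-component link $L\subset S^3$ has an Alexander polynomial $\Delta_L\in\mathbb Z[t_1^{\pm1},\dots,t_\mu^{\pm1}]$, defined up to units. We write $\doteq$ for equality up to units, and call such polynomials *link polynomials*.

Traldi [Tr2] studies what the multivariate Alexander module, and the quandles derived from it, record about classical links. Behind that subject lies the question of which algebraic data actually come from links. Its basic form is Fox's Problem 2 [F]: *characterize the link polynomials*.

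**Previous results.**

- Seifert [Se] solved the problem for knots, and Hosokawa [Ho] solved it for the one-variable polynomial of links.
- Torres [To] gave necessary conditions for all $\mu$.
- For two components, the Torres conditions suffice when the linking number is $\pm1$ (Levine [L1]) or $0$ (Bailey [B]). Bailey also described the modules of two-component links by presentation matrices of unbounded size.
- Hillman [Hi] showed that the Torres conditions are insufficient. Platt [P] showed this for every linking number other than $0,\pm1,\pm2$.
- Kidwell [K], Traldi [Tr1] and Levine [L2] found constraints on the lowest-order terms at $(1,\dots,1)$.

Cimasoni [C] summarized the situation by saying that a complete algebraic characterization "remains out of reach". I know of no later solution and no earlier undecidability result for this problem.

**Theorem 1.** *Let $D\subset\mathbb N$ be an infinite recursively enumerable set. For every sufficiently large $\mu$ there is $\Psi\in\mathbb Z[n][t_1^{\pm1},\dots,t_\mu^{\pm1}]$ such that, for all $n\in\mathbb N$,*
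$$\Psi(n)\text{ is a link polynomial}\iff n\in D.$$

**Corollary 2.** *For every sufficiently large $\mu$:*

1. *The set of $\mu$-variable link polynomials is complete among recursively enumerable sets. In particular, it is undecidable.*
2. *No effectively listed family of decidable necessary conditions characterizes it.*
3. *No computable function of a link polynomial bounds the least crossing number of a link realizing it.*
4. *If ZFC is consistent, some polynomial is not a link polynomial, but ZFC cannot prove this.*

*Proof.* Link polynomials can be enumerated by listing diagrams. Taking $D$ to be the halting set gives (1). If (2), (3) or (4) failed, the complement would also be recursively enumerable. ∎

The number of components needed is large, and I have not estimated it. The theorem does not settle the two-component case.

**Outline.** Sections 3 and 4 encode Diophantine equations in the minors of an alternating 3-form. This form will be the triple linking form, which governs the lowest-order terms of $\Delta$. Section 5 realizes each 3-form by a link whose *entire* polynomial is given by an exact formula. For our forms, that formula does not depend on the Diophantine solution. Section 6 combines these facts, and Section 7 forces the linking numbers by cabling.

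Several ideas come from elsewhere. Encoding equations by matrix completion is in the style of von Staudt and Shitov [Sh]. Differentiating a determinantal identity twice is in the spirit of Mignon and Ressayre [MR]. Section 5 combines the surgery method of Levine and Bailey with a form of Matveev's Borromean surgery [Mv].

## 2. Conventions and quoted results

Put $\mathcal O=\mathbb Z[1/2]$. We expand Laurent polynomials in the variables $y_i=t_i-1$. For an alternating 3-form $\omega$ on $\mathbb Z^m$, define the skew matrix
$$\theta(y)=\theta^\omega(y)=\big(\omega(y,e_i,e_j)\big)_{i,j}.$$
The principal submatrix of a matrix $M$ on an index set $T$ is written $M_T$. For a link, put $l_i=\prod_{j\ne i}t_j^{\operatorname{lk}(K_i,K_j)}$.

**(F1)** Every recursively enumerable $D\subset\mathbb N$ is the set of first coordinates of the integer solutions of some polynomial equation (Davis–Putnam–Robinson–Matiyasevich [Ma]).

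**(F2)** If $L$ has at least three components, then $\Delta_L|_{t_i=1}\doteq(l_i-1)\Delta_{L\setminus K_i}$ [To].

**(F3)** Suppose $L$ has $m\ge2$ components and all linking numbers vanish. Its triple linking numbers form an integral 3-form $\omega$, compatible with passing to sublinks. For any index $p$,
$$\Delta_L=\pm\frac{y_1\cdots y_m}{y_p^2}\det\theta^\omega(y)_{\{1,\dots,m\}\setminus p}+(\text{terms of degree}>2m-3).$$

Here is how this normalization follows from [Tr1, L2]. Over $\mathbb Z[[y]]$, the Alexander module has a presentation matrix $(y_ic_{ij})$ with $c=\pm\theta+{}$higher terms. This matrix kills the column $(y_j)$, and a combination of its rows with unit coefficients vanishes. So its $(m-1)$-minors generate $f\cdot(y_1,\dots,y_m)$, where $y_pf$ is the $p$-th principal minor. This ideal is also $\Delta_L\cdot(y_1,\dots,y_m)$ [EN]. Thus $\Delta_L$ is $f$ times a unit.

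**(F4)** We use Reidemeister torsion $\tau$, taken to be $0$ in the non-acyclic case, and its multiplicativity [Tu]. The exterior of a link with at least two components in a homology sphere has $\tau\doteq\Delta$. If $F$ is a surface and the circle factor maps to a monomial $u\ne1$, then $\tau(F\times S^1)\doteq(u-1)^{-\chi(F)}$.

**(F5)** Every integral homology sphere can be turned into $S^3$ by successive $\pm1$ surgeries on knots [Sa].

## 3. Systems of quadratic forms

A *system* consists of:

- an integer $d$, and a lattice $Z$ with fixed coordinates $z_\alpha$;
- a finite set $\mathcal R$ of *rows*, and a direct summand $Z_r\subset Z$ for each row;
- integral quadratic forms $q_{rr'}=-q_{r'r}$ on $Z$.

A *solution* is a family of linear maps $w_r:Z_r\to V$, where $V$ is the standard symplectic lattice of rank $2d$, such that
$$\langle w_r(z),w_{r'}(z)\rangle=q_{rr'}(z)\qquad(z\in Z_r\cap Z_{r'}).$$
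In a *weak solution*, $V$ may be any free unimodular symplectic $\mathcal O$-module of rank at most $2d$. Moreover, each equation need only hold up to a sign depending on $\{r,r'\}$.

A system is *rich* if all $Z_r=Z$ and there is a coordinate $\zeta$ with the following property. For each $r$, the span of the forms $q_{rr'}$ $(r'\in\mathcal R)$ contains $\zeta z_\alpha$ for every coordinate $z_\alpha$, including $z_\alpha=\zeta$.

A family of systems indexed by $n\in\mathbb N$ *encodes* $D$ if:

- only the forms $q_{rr'}$ depend on $n$, and their coefficients lie in $\mathbb Z[n]$;
- there is a solution when $n\in D$;
- there is no weak solution when $n\notin D$.

**Proposition 3.** *Every recursively enumerable $D$ is encoded by a family of rich systems.*

*Proof.* **Step 0: equations.** Take an equation from (F1). Following J. Robinson [R], add for each unknown $X$ the equation $7X^2+2=A^2+B^2+C^2$, with new unknowns $A,B,C$.

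If $X\in\mathbb Z$, the left side is $1$, $2$ or $6$ mod $8$, so it is a sum of three integer squares. If $X=u/2^k$ with $u$ odd and $k\ge1$, then $4^k(7X^2+2)\equiv7\pmod 8$, so it is not a sum of three rational squares.

Introducing more unknowns, we obtain equations in $X_1,\dots,X_k$ of the three types
$$X_i=1\ \ (i\neq1),\qquad \sum_{i\in T}X_i=0,\qquad X_iX_j=X_l.$$
Every $n\in D$ is the value of $X_1$ in an integer solution. Every solution over $\mathcal O$ has $X_1\in D$.

**Step 1: partially prescribed pairings.** Let $d=k+3$. Take a symplectic basis $e_0,\dots,e_k,e',e''$ and $f_0,\dots,f_k,f',f''$. A *pattern* is a combination of the $e$'s alone or of the $f$'s alone, whose coefficients are $0$, $1$ or a blank $\square$, with at least one $1$. We use the following patterns and orthogonality requirements.

- Take $a=e_0+\sum_{i\ge1} a_ie_i$, where $a_i=1$ if $X_i=1$ is an equation, and $a_i$ is blank otherwise.
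- For each sum equation, require $\sum_{i\in T}f_i\perp a$.
- For each equation $X_iX_j=X_l$, take $c=e_0+\square e'+\square e''$ and $\tilde c=e_0+e'+\square e''$. Call their blanks $p,q,\tilde p$. Require a pattern $\square f'+f''$ orthogonal to both, which says $q=p\tilde p$. Require a pattern $\square f_0+f_i+f'$ orthogonal to $a$ and $c$, which says $p=a_i$. Two similar patterns say $q=a_l$ and $\tilde p=a_j$.

Filling the blanks subject to these requirements is equivalent to solving the equations with $X_i=a_i$.

The *frame vectors* are $e_i$, $f_i$, $e_i-e_j$, $f_i-f_j$, $\sum e_i$ and $\sum f_i$, where indices now run over all $d$ positions. Let $\mathcal J$ be the list of patterns and frame vectors. Prescribe the following pairings $c_{jk}$ between members of $\mathcal J$:

- every pairing with a frame vector whose value involves no blank;
- the required orthogonalities;
- $\langle a,f_1\rangle=n$.

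If $n\in D$, integer vectors with these pairings exist.

Conversely, suppose vectors in a unimodular symplectic $\mathcal O$-module of rank at most $2d$ have these pairings up to signs. The vectors named $e_i,f_i$ form a basis. Change their signs so that the vector named $\sum e_i$ really is their sum and $\langle e_i,f_i\rangle=1$.

The vector named $\sum f_i$ has coefficients $\pm1$ and pairs to $\pm d$ with $\sum e_i$. So it is $\pm\sum f_i$. Orthogonality to these two sums shows that the vectors named $e_i-e_j$ and $f_i-f_j$ are also correct up to sign. Hence each pattern vector fits its pattern after an overall change of sign. We obtain a solution over $\mathcal O$ with $X_1=\pm n$. Since $D\subset\mathbb N$, we get $n\in D$.

**Step 2: a system.** Order $\mathcal J$. Let $Z$ have a coordinate $\sigma$, and a coordinate $z_\pi$ for each unprescribed pair $\pi=\{j<k\}$. The rows are the elements of $\mathcal J$, together with symbols $(\pi,i)$ for $1\le i\le2d$.

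For each $\pi=\{j<k\}$, impose the equation $z_\pi=0$ on $Z_j$ and the equation $z_\pi=\sigma$ on $Z_k$. Put $Z_{(\pi,i)}=\{\sigma=0\}$. With $b_1,\dots,b_{2d}$ the symplectic basis, put
$$q_{jk}=c_{jk}\sigma^2\ \text{ for prescribed pairs},\qquad q_{(\pi,i),(\pi',i')}=\langle b_i,b_{i'}\rangle z_\pi z_{\pi'}.$$
All other forms are zero.

Vectors $v_j$ as in Step 1 give the solution $w_j=\sigma v_j$, $w_{(\pi,i)}=z_\pi b_i$, because $\sigma$ vanishes on $Z_j\cap Z_k$ for unprescribed pairs.

Conversely, take a weak solution. Let $0\ne z\in Z_j$ have $\sigma(z)=0$, and choose $\pi$ with $z_\pi(z)\neq0$. The $2d$ vectors $w_{(\pi,i)}(z)$ have nonsingular Gram matrix and are orthogonal to $w_j(z)$. So $w_j(z)=0$. Thus $w_j=\sigma v_j$ for some $v_j$. For a prescribed pair, $Z_j\cap Z_k$ contains a point with $\sigma=1$, so $\langle v_j,v_k\rangle=\pm c_{jk}$. This family therefore encodes $D$.

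**Step 3: a rich system.** Let $k_{r,1},k_{r,2},\dots$ be the independent linear forms just used to define $Z_r$. Any subset of $\{\sigma,z_\pi,z_\pi-\sigma\}$ spans a direct summand of $Z^*$. So an integral quadratic form vanishing on $Z_r\cap Z_{r'}$ lies in the ideal generated by the $k_{r,i}$ and $k_{r',i}$.

Let $\mathcal E$ consist of all pairs $(r,i)$ and one more symbol $o$. Put $\tilde d=d+|\mathcal E|$. Enlarge $Z$ to $\tilde Z$ by adding a coordinate $\zeta$ and more than $2\tilde d\,|\mathcal R|$ *spare* coordinates. For an old row $r$, define $k_{r,\epsilon}$ to be $k_{r,i}$ if $\epsilon=(r,i)$, to be $\zeta$ if $\epsilon=o$, and to be $0$ otherwise.

Add a row $(\epsilon,\alpha)$ for each $\epsilon\in\mathcal E$ and each coordinate $z_\alpha$ of $\tilde Z$. Give every row the domain $\tilde Z$. Keep the old forms, and put
$$q_{r,(\epsilon,\alpha)}=k_{r,\epsilon}z_\alpha,\qquad q_{(\epsilon,\alpha),(\epsilon',\alpha')}=\zeta\,(\delta_{\epsilon' o}z_{\alpha'}-\delta_{\epsilon o}z_\alpha).$$
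The pairings of any row with the rows $(o,\alpha)$ and with one old row span all $\zeta z_\alpha$. So this system is rich.

Given a solution of the old system, extend each $w_r$ to $Z$. By the first paragraph, there are integral linear forms $h_{r,\epsilon}$, with $h_{r,o}=0$, such that
$$q_{rr'}-\langle w_r,w_{r'}\rangle=\sum_\epsilon(k_{r,\epsilon}h_{r',\epsilon}-k_{r',\epsilon}h_{r,\epsilon}).$$
Different pairs $\{r,r'\}$ involve different forms $h$, so these choices do not conflict. Add to $V$ a hyperbolic plane $\langle e_\epsilon,f_\epsilon\rangle$ for each $\epsilon$. A solution of the new system is
$$\tilde w_r=w_r+\sum_\epsilon(k_{r,\epsilon}e_\epsilon+h_{r,\epsilon}f_\epsilon),\qquad \tilde w_{(\epsilon,\alpha)}=z_\alpha f_\epsilon+\zeta e_o.$$

Conversely, take a weak solution $\tilde w$ of the new system. By counting dimensions, there is an integral $p\ne0$, supported on the spare coordinates, with $\tilde w_r(p)=0$ for all old rows $r$. Choose $\alpha$ with $z_\alpha(p)\ne0$, and put $g_\epsilon=\tilde w_{(\epsilon,\alpha)}(p)$. These vectors are pairwise orthogonal, since $\zeta(p)=0$. Polarizing the equation for $q_{r,(\epsilon,\alpha)}$ at $(p,z)$ gives
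$$\langle\tilde w_r(z),g_\epsilon\rangle=\pm z_\alpha(p)\,k_{r,\epsilon}(z).$$

For fixed $r$, the nonzero forms $k_{r,\epsilon}$ are independent, and each $\epsilon$ occurs for some $r$. So the $g_\epsilon$ are independent. Let $U$ be the saturation of their span. Then $U^\perp/U$ is unimodular of rank at most $2d$, and $\tilde w_r(Z_r)\subset U^\perp$. This gives a weak solution of the old system. ∎

## 4. Three-forms

Fix a rich system. Let $H$ index the standard basis of $Z\oplus Z^*\oplus V$, so that $|H|=2N$ with $N=\operatorname{rk}Z+d$. Put $W=\{0\}\sqcup\mathcal R$. For a vector $y$ indexed by $W\sqcup H$, write $\xi$ for its $H$-part and $z$ for its $Z$-part.

Let $S^q(y)$ be the unique skew $W\times W$ matrix with
$$S^q_{rr'}=-q_{rr'}(z)/y_0\quad(r,r'\in\mathcal R),\qquad S^q\cdot(y_i)_{i\in W}=0.$$

**Lemma 4.** *If the system has a solution, there is an integral 3-form $\omega$ such that $\det\theta_H=y_0^{2N}$ and the Schur complement of $\theta_H$ in $\theta$ is $S^q$.*

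*Proof.* Give $Z\oplus Z^*\oplus V$ the symplectic form
$$J((z,z',v),(z_1,z_1',v_1))=z_1'(z)-z'(z_1)+\langle v,v_1\rangle.$$
Put $A_0=1$, and for $r\in\mathcal R$ put $A_r(z,z',v)=(0,\langle w_r(\cdot),v\rangle,w_r(z))$. Each form $J(A_r\cdot,\cdot)$ is alternating. Any product of three operators $A_r$ with $r\in\mathcal R$ vanishes.

Define $\omega(e_r,\xi,\eta)=J(A_r\xi,\eta)$ for $r\in W$ and $\xi,\eta\in\mathbb Z^H$. Let $\omega$ vanish on basis triples that do not have exactly one index in $W$.

With $A_y=\sum_{r\in W}y_rA_r$, we have $\theta_H=J(A_y\cdot,\cdot)$, whose determinant is $y_0^{2N}$. For $r,r'\in\mathcal R$, the Schur complement has entry
$$-J(A_r\xi,A_y^{-1}A_{r'}\xi)=-J(A_r\xi,A_{r'}\xi)/y_0=-q_{rr'}(z)/y_0.$$
It kills $(y_i)_{i\in W}$, because $\theta(y)y=0$. ∎

The converse assumes nothing about the shape of the 3-form.

**Lemma 5.** *Suppose an integral 3-form $\omega$ satisfies:*

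1. *$\det\theta_H=(64y_0)^{2N}$ for $y$ supported on $\{0\}\cup H$;*
2. *for distinct $r,r'\in\mathcal R$ and $y$ supported on $\{0,r,r'\}\cup H$,*
$$\det\theta_{\{r,r'\}\cup H}=(64y_0)^{2N}\,\big(64\,q_{rr'}(z)/y_0\big)^2.$$

*Then the system has a weak solution.*

*Proof.* Let $P(y)$ be the Pfaffian of $\theta(y)_H$, and put $J=\theta(e_0)_H$. By (1), $J$ is unimodular on $\mathcal O^H$.

For $y$ near $e_0$, let $\pi_r(y)=e_r+\eta_r(y)$ be the unique vector with $\eta_r\in\mathbb R^H$ and $\omega(y,\pi_r,\eta)=0$ for all $\eta\in\mathbb R^H$. The Schur complement of $\theta_H$ has entries $S_{rr'}=\omega(y,\pi_r,\pi_{r'})$. Derivatives of $\pi_r$ lie in $\mathbb R^H$. So the derivative in any direction $u$ is
$$\partial_uS_{rr'}=\omega(u,\pi_r,\pi_{r'}).\tag{4.1}$$
In particular, $\partial_{\pi_r}S_{rr'}=0$.

On the coordinate subspace indexed by $\{0,r,r'\}\cup H$, hypothesis (2) gives
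$$S_{rr'}=\pm64^{N+1}y_0^{N-1}q_{rr'}(z)/P.\tag{4.2}$$
The vector $\pi_r$ lies in this subspace and has zero $e_0$-coordinate. Therefore, at $y=e_0+\xi$,
$$\partial_{\eta_r}q_{rr'}=\phi_r\,q_{rr'},\qquad\text{where }\phi_r=(\partial_{\pi_r}P)/P.$$
The function $\phi_r$ does not depend on $r'$. By richness, the same equation holds with $\zeta^2$, and then with each $\zeta z_\alpha$, in place of $q_{rr'}$. It follows that
$$z_\alpha(\eta_r(e_0+\xi))=\tfrac12\phi_r(e_0+\xi)\,z_\alpha(\xi)\quad\text{for all }\alpha.\tag{4.3}$$

Let $A_r$ be the derivative of $\xi\mapsto\eta_r(e_0+\xi)$ at $0$. Differentiating the equation defining $\pi_r$ gives
$$J(A_r\xi,\eta)=-\omega(\xi,\pi_r(e_0),\eta).$$
So $A_r$ is defined over $\mathcal O$, and $J(A_r\cdot,\cdot)$ is alternating. In particular, $A_r$ is $J$-self-adjoint.

Differentiating (4.1) gives $\partial_\xi^2S_{rr'}(e_0)=-2J(A_r\xi,A_{r'}\xi)$. By (1) and (4.2),
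$$J(A_r\xi,A_{r'}\xi)=\pm64\,q_{rr'}(z).\tag{4.4}$$

Let $L_0\subset\mathcal O^H$ be the summand $\{z=0\}$. By (4.3), subtracting a scalar in $\mathcal O$ from $A_r$ makes its image lie in $L_0$. This subtraction preserves self-adjointness and (4.4), so we make it.

By (4.4), the differential of $\pm64\,q_{rr'}$ at $\xi$ is $J((A_{r'}A_r-A_rA_{r'})\xi,\cdot)$, which is $J$-dual to a vector in $L_0$. By richness, these differentials span all the $z_\alpha$ over $\mathbb Q$. Hence $L_0^\perp\subset L_0$.

The module $L_0/L_0^\perp$, with the form $J/64$, is unimodular of rank $2N-2\operatorname{rk}Z=2d$. By (4.4), the maps $z\mapsto[A_r(z,0,0)]$ are a weak solution. ∎

## 5. An exact realization theorem

In this section $W$ and $H$ are any disjoint finite sets with $|W|\ge2$. Order their union, and let $m$ be its size. Put $R=\mathbb Z[t_i^{\pm1}:i\in W\cup H]$, with augmentation ideal $I$. Let $s$ be another variable, and let $\mathbb F$ be the fraction field of $R[s^{\pm1}]$. A bar inverts all variables, and $*$ denotes conjugate transpose. Put $x_i=t_i-t_i^{-1}$.

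**Theorem 6.** *There are $G\in R$ and a $W\times W$ matrix $\Omega$ over $R$, depending only on $W$ and $H$, with the following properties.*

*(a) $G(1)=1$. Row $i$ and column $i$ of $\Omega$ are divisible by $t_i-1$. The linear part of $\Omega$ is $\pm\operatorname{diag}(y_i)$.*

*(b) Let $\omega$ be an integral 3-form, and put*
$$M_{ij}=8(1+t_i^{-1})(1+t_j)\,\theta^\omega(x)_{ij}.$$
*Suppose $\det M_H\ne0$, and let $S$ be the Schur complement of $M_H$. Then*
$$G\,(s-1)^{|W|-1}\prod_{h\in H}(t_h-1)\cdot\det M_H\cdot\det\Big(1+\frac{s+1}{2(s-1)}\,S\Omega\Big)\tag{5.1}$$
*is the Alexander polynomial of a link in $S^3$. Its components are $K_s$ and $K_i$ for $i\in W\cup H$. We have $\operatorname{lk}(K_s,K_i)=1$ for $i\in W$, and all other linking numbers vanish.*

Setting $s=-1$ shows that (5.1) is nonzero.

### 5.1. Algebraic lemmas

Let $\partial$ be the row vector $(t_i-1)$, and put $\mathcal K=\ker\partial\subset R^m$. Note that $\mathcal K\subset IR^m$.

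**Lemma 7.** *If a matrix $A$ has entries in $I^2$ and $\partial A=0=A\partial^*$, then $A=\sum_l v_lw_l^*$ with $v_l,w_l\in\mathcal K$.*

*Proof.* We use the exact Koszul complex
$$\Lambda^3R^m\xrightarrow{d_3}\Lambda^2R^m\xrightarrow{d_2}R^m\xrightarrow{\partial}R.$$
Write $A=d_2X$. Since $d_2X\partial^*=0$, we have $X\partial^*=d_3u$ for some $u$.

The linear parts of $d_2$ and $d_3$ are contraction with the generic vector $y$, which is injective on constant multivectors. Comparing linear parts gives $X(1)=0$, and then $u(1)=0$. So $u=Y\partial^*$ for some matrix $Y$.

Now $A=d_2(X-d_3Y)$. The columns of $d_2$ and of $(X-d_3Y)^*$ all lie in $\mathcal K$. ∎

Forms will be linear in the first variable and conjugate-linear in the second. A form on a submodule of a free module is *extendable* if it equals $(v,w)\mapsto w^*Xv$ for a matrix $X$ of integer Laurent polynomials. We write $\equiv$ for equality modulo extendable forms.

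If $P$ is a surjective matrix over $\mathbb F$ and $B$ is a form on $\ker P$, put
$$\det\nolimits_PB=\det\begin{pmatrix}B&P^*\\P&0\end{pmatrix}.$$
Here we use any matrix over $\mathbb F$ representing $B$. The choice does not affect the result.

Now take three independent variables $a,b,c$. Put $\partial'=(a-1,b-1,c-1)$ and $\mathcal K'=\ker\partial'$. This module is generated by the columns of the skew matrix $\kappa=(\kappa_1\ \kappa_2\ \kappa_3)$, where
$$\kappa_1=(0,c-1,1-b)^T,\quad\kappa_2=(1-c,0,a-1)^T,\quad\kappa_3=(b-1,1-a,0)^T.$$

**Lemma 8.** *There is a form $\Theta$ on $\mathcal K'$ such that:*

1. *$\Theta^*=bc\,\Theta\equiv\Theta$, and $\det_{\partial'}\Theta$ is a unit.*
2. *There is a matrix $T$ with columns in $\mathcal K'$ and the same linear part as $\kappa$, such that $\Theta(Tu,w)=w^*u$ for all $u$ and all $w\in\mathcal K'$.*
3. *Give the generators of $\pi_1T^3$ the values $a,b,c$. The equivariant Seifert form of an oriented ribbon surface with core the standard 1-skeleton of $T^3$ is $\equiv\pm\Theta$. The sign changes with the orientation of $T^3$.*

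*Proof.* For $v\in\mathcal K'$, put $p(v)=v_1$ and $q(v)=v_1-(b-1)v_2=av_1+(c-1)v_3$. Define
$$\Theta(v,w)=\frac{p(v)\overline{p(w)}-q(v)\overline{q(w)}}{(b-1)(c-1)}.$$
Clearly $\Theta^*=bc\,\Theta$. Direct substitution gives
$$\Theta(\kappa_1,w)=\bar w_1-(\bar b-1)\bar w_2,\qquad\Theta(\kappa_2,w)=\bar b\bar w_2,\qquad\Theta(\kappa_3,w)=a\bar c\bar w_3.\tag{5.2}$$
So $\Theta$ takes Laurent polynomial values, and $T=(\kappa_1+(1-b)\kappa_2,\ b\kappa_2,\ \bar ac\kappa_3)$ satisfies (2).

In the coordinates $v_1,v_2$, the determinant of $\Theta$ is a unit times $(c-1)^{-2}$. Bordering by $\partial'$ multiplies it by $-(c-1)(\bar c-1)$. So $\det_{\partial'}\Theta$ is a unit.

A form whose Gram matrix on the $\kappa_i$ has entries in $(a-1,b-1,c-1)^2$ is extendable. Indeed, since $\sum\partial'_i\kappa_i=0$, Lemma 7 applies to the conjugate of the Gram matrix. As $\kappa^T=-\kappa$, the Gram matrix then has the form $\kappa^*X\kappa$. In particular $(bc-1)\Theta\equiv0$, which completes (1).

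For (3), homotope the push-off of the 1-skeleton to the translate of the 1-skeleton by $(\frac12,\frac12,\frac12)$. The edge crossings during this homotopy change the linking form by an extendable form. In $\mathbb R^3$, the cycle $\kappa_i$ bounds a unit square. That square meets the translated grid once, in an edge of direction $i$.

So the new form sends $(\kappa_i,w)$ to $\pm(\text{monomial})\,\bar w_i$. By cyclic symmetry, the sign is independent of $i$. Compare with (5.2) and apply the preceding paragraph. ∎

We will use Lemma 8 after substituting $(a,b,c)=(t_i^p,t_j,t_k)$, with $i,j,k$ distinct and $p\neq0$, and extending scalars to $R$. This extension is flat.

**Lemma 9.** *After this substitution, an extendable hermitian form on $\mathcal K'\subset R^3$ is represented by a hermitian matrix over $R$. The same holds for direct sums of such modules and free modules.*

*Proof.* Let $X$ represent the form, and put $A=X-X^*$. For $v\in\mathcal K'$ we have $Av=\varphi(v)\partial'^*$, with $\varphi:\mathcal K'\to R$ linear. By exactness of the dual Koszul complex, $\varphi$ extends to a row vector. So $A=\partial'^*\varphi+\psi\partial'$ for some column $\psi$.

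The equation $A^*=-A$ gives $\psi+\varphi^*=\beta\partial'^*$ with $\beta+\bar\beta=0$. Write $\beta=\nu-\bar\nu$. The matrix $X_0=\partial'^*\varphi+\nu\partial'^*\partial'$ represents the zero form, and $X_0-X_0^*=A$. Hence $X-X_0$ is the required matrix.

For a direct sum, treat the diagonal blocks in this way, and choose the other blocks in adjoint pairs. ∎

### 5.2. A surgery formula

Let $Y=Y_0\#Y_1\#\cdots\#Y_r$ be a connected sum of compact oriented 3-manifolds with empty or toral boundary. The summand $Y_k$ is joined to $Y_0$ along a sphere $\Sigma_k$. Let $\rho$ be a homomorphism from $\pi_1Y$ to the group of monomials, and assume each $Y_k$ is $\mathbb F$-acyclic.

Let $C=C_1\cup\dots\cup C_e$ be a framed link with $\rho(C_i)=1$. Choose lifts to the cover, and write $C_v=\sum v_i\tilde C_i$. Let $P$ be the $r\times e$ matrix of equivariant intersections of $C$ with the spheres. For $v,w\in\ker P$, let $B(v,w)$ be the equivariant linking number of $C_v$ with the framing push-off of $C_w$.

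**Lemma 10.** *If $P$ has rank $r$, the surgered manifold satisfies $\tau(Y_C)\doteq\prod_k\tau(Y_k)\cdot\det_PB$.*

*Proof.* By Mayer–Vietoris, $H_2(Y;\mathbb F)$ has the spheres as a basis. Intersection with the spheres identifies $H_1(Y;\mathbb F)$ with $\mathbb F^r$, and the other groups vanish. In particular $B$ is defined. With these bases, the torsion of $Y$ is $\prod\tau(Y_k)$.

Let $\mathcal W$ be the trace of the surgery. The homology of $(\mathcal W,Y)$ is $\mathbb F^e$, in degree 2, based by the cores. The homology of $(\mathcal W,Y_C)$ is likewise based by the cocores. The only nonzero homology of $\mathcal W$ lies in the exact sequence
$$0\to H_2(Y)\to H_2(\mathcal W)\to\mathbb F^e\xrightarrow{P}H_1(Y)\to0.$$
The map $H_2(\mathcal W)\to H_2(\mathcal W,Y_C)$ is intersection with the cores. It sends the spheres to the columns of $P^*$. It sends a lift of $v\in\ker P$ to $Bv$ modulo $\operatorname{im}P^*$.

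After a change of basis of determinant one, $P=(0\ \ P_1)$. Multiplicativity for the two pairs then gives
$$\tau(Y_C)\doteq\prod\tau(Y_k)\cdot\det P_1\cdot\det P_1^*\cdot\det(B|_{\ker P}).$$
This is the stated formula. If $B$ is singular, both sides are zero. ∎

We also need to control $B$. Suppose $C$ lies in a collar $F\times[0,1]$ of a connected oriented surface $F\subset Y$, where $\rho(\pi_1F)$ is the group generated by all the $t_i$. Use the blackboard framing. The homology classes of the curves define a map $\gamma:R^e\to H_1(F;R)$, and every such map occurs.

Let $\lambda$ be the equivariant Seifert form of $F$, defined on classes that bound in $Y$ over $\mathbb F$. Let $\Omega_F$ be the equivariant intersection form of $F$. Let $X$ be the matrix over $R$ that counts equivariantly the crossing changes needed to move $C$ entirely below its push-off. With the appropriate sign convention for $\Omega_F$,
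$$B=\gamma^*\lambda\gamma+X,\qquad X-X^*=\gamma^*\Omega_F\gamma,\qquad\lambda^*-\lambda=\Omega_F.\tag{5.3}$$

Clasping $C_i$ with $C_j$ along an arc of monodromy $u$ adds $\pm(uE_{ij}+\bar uE_{ji})$ to $X$. A kink adds $\pm E_{ii}$. Thus **we can add any hermitian matrix to $X$ without changing $\gamma$.**

### 5.3. Proof of Theorem 6

**Step 1: a lattice.** Give $\mathbb Z^{10}$ the form $\Gamma=\operatorname{diag}(1,\dots,1,-1)$, and let $\chi$ be the sum of the coordinates. Put
$$\mathbf e=(1,0,\dots,0),\qquad\mathbf f=(1,1,1,1,1,1,-1,-1,-1,-3).$$
Their Gram matrix is $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, and $\chi(\mathbf e)=1$, $\chi(\mathbf f)=0$. Their orthogonal complement $E$ is positive definite and unimodular, of rank 8.

The integers $\Gamma(u,u)$, $\chi(u)$ and $\Gamma(\mathbf f,u)$ have the same parity. So $E$ is even, and $\chi_E=\chi|_E$ is divisible by 2. The vector dual to $\chi_E$ is $(0,0,0,0,0,0,2,2,2,2)$, which has norm 8.

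Write the Gram matrix of $E$ as $U+U^T$ with $U$ integral. Put $U(t)=U+tU^T$ and $g(t)=\det U(t)$. Then $g(1)=1$. By Lemma 8, the form $\Theta\otimes U(bc)$ on $\mathcal K'\otimes E$ is hermitian and is $\equiv\Theta\otimes\Gamma|_E$.

**Step 2: blocks.** A *block* is a triple $(a,b,c)=(t_i^p,t_j,t_k)$ with $i<j<k$ and $p\ne0$. Define $\iota_0:R^3\to R^m$ by sending the basis vectors to $-\frac{t_i^p-1}{t_i-1}e_i$, $-e_j$ and $-e_k$. Then $\partial\iota_0=-\partial'$. Associate to the block the matrix
$$g(bc)\,\overline{g(bc)}\;\big(\chi_EU(bc)^{-1}\chi_E^T\big)\;\iota_0T\iota_0^*.\tag{5.4}$$

This is the push-forward of the inverse of $\Theta\otimes U(bc)$ under the map $g(bc)\,\iota_0\otimes\chi_E$. So it is hermitian and is killed by $\partial$. Its entries lie in $4R$. Its linear part is $-8p\,\theta^{\omega'}(y)$, where $\omega'=e_i^*\wedge e_j^*\wedge e_k^*$.

For each $i<j<k$, choose nonzero integers $p,p'$ with $p+p'=-4\,\omega(e_i,e_j,e_k)$. Take four blocks, with exponents $p,p,p',p'$. Let $M_1$ be the sum of (5.4) over all these blocks.

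Both $M_1$ and $M$ are hermitian, killed by $\partial$, and divisible by 8. Both have linear part $64\,\theta^\omega(y)$. Apply Lemma 7 to $(M-M_1)/8$ and symmetrize. This gives
$$M-M_1=\sum_l\big((2v_l)(2w_l)^*+(2w_l)(2v_l)^*\big),\qquad v_l,w_l\in\mathcal K.\tag{5.5}$$

**Step 3: the manifold.** Start with an unknot $K_s$, meridians $K_i$ $(i\in W)$ of $K_s$, and split unknots $K_h$ $(h\in H)$. The exterior of this link is the connected sum of $Y_0=\mathbb D\times S^1$ with $|H|$ solid tori, where $\mathbb D$ is a disc with $|W|$ holes.

Form $Y$ by adding ten summands $T^3$ for each block, with $\rho$ sending their generators to $a,b,c$. Orient them so that the signs in Lemma 8(3) are those of $\Gamma$. By (F4), the product of the torsions of all the summands is
$$(s-1)^{|W|-1}\prod_{h\in H}(t_h-1)^{-1}.\tag{5.6}$$

Let $F_0$ be a slightly shrunken copy of $\mathbb D$, joined by a band to a core annulus in each solid torus. Then $H_1(F_0;R)=\mathcal K$. Its intersection form $\Omega_0$ is extendable, by counting intersections of the edges of two transverse spines. Form $F$ by joining $F_0$ by a band to a ribbon surface, as in Lemma 8(3), in each $T^3$.

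A cycle $\alpha$ in $\mathbb D$ sweeps out a chain with boundary $(s^{\pm1}-1)\alpha$. So $\lambda=\pm\Omega_0/(s^{\pm1}-1)$ on $H_1(\mathbb D;R)$. The last identity in (5.3) forces the first sign to be $+$. Thus, on $H_1(\mathbb D;R)$,
$$\lambda+\tfrac12\Omega_0=\frac{s+1}{2(s-1)}\,\Omega=:L,\tag{5.7}$$
where $\pm\Omega$ is a matrix for the intersection form of $\mathbb D$.

To compute this matrix, use two systems of lassos with different base points, the second with smaller loops. A lifted lasso is $(1-t_i)\cdot\text{tail}+\text{loop}$. Crossings between tails contribute multiples of $(t_i-1)(t_j-1)$. The only other crossings occur where the $i$-th tail of the second system crosses the $i$-th loop of the first. There is one for each $i$, with a sign independent of $i$. This proves the assertions about $\Omega$ in (a).

**Step 4: the curves.** For each block, write $g(bc)-1=\partial'u_0$, and put
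$$\psi(v)=(g(bc)-1)v-(\partial'v)u_0.$$
Then $\psi$ maps $R^3$ into $\mathcal K'$, and equals $g(bc)-1$ on $\mathcal K'$. Define $\iota:R^3\otimes\mathbb Z^{10}\to R^m$ by
$$\iota(v\otimes u)=\chi(u)\,\iota_0v+\chi(u_E)\,\iota_0\psi(v),$$
where $u_E$ is the $E$-component of $u$.

The thirty standard basis vectors of $R^3\otimes\mathbb Z^{10}$ correspond to the edges of the 1-skeleta of the block's ten tori. For each such vector $v$, the chain $v+\iota v$ is a cycle on $F$. Choose a *block curve* in this class.

Also choose *correction curves* in the collar of $F_0$, in the classes $2v_l$ and $2w_l$ of (5.5). Extend $\iota$ by sending their basis vectors to these classes. Let $C$ be the link formed by all these curves.

Up to units, the rows of $P$ are $\partial'$ for each $T^3$, and $(t_h-1)\iota_h$ for each $h\in H$. Here $\iota_h$ is the $h$-th coordinate of $\iota$. Let $\mathcal M$ be the kernel over $R$ of the rows of the first kind. It is the direct sum of the modules $\mathcal K'\otimes\mathbb Z^{10}$ and the free module on the correction curves. On $\mathcal M$, put
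$$\Xi=\bigoplus_{T^3}\lambda_{T^3}+X-\tfrac12\iota^*\Omega_0\iota.$$
By (5.3), $\Xi$ is hermitian. By (5.3) and (5.7), $B$ is the restriction of
$$\Xi+\iota_W^*L\,\iota_W\tag{5.8}$$
to $\{\iota_H=0\}$, where $\iota_W$ and $\iota_H$ are the two parts of $\iota$.

**Step 5: prescribing $\Xi$.** Split each $\mathbb Z^{10}$ as $E\oplus\mathbb Z\mathbf e\oplus\mathbb Z\mathbf f$. The matrix $\iota$ is divisible by 2 on all the free summands except those of the form $R^3\otimes\mathbf e$. Hence $\frac12\iota^*\Omega_0\iota$ is extendable, except on pairs of $\mathbf e$-summands.

By Lemmas 8 and 9, and the freedom to alter $X$, we may therefore arrange that $\Xi$ is as follows:

- $\Theta\otimes U(bc)$ on each $\mathcal K'\otimes E$;
- $\Theta$ and $\Theta^*$ between the $\mathbf e$-summand and the $\mathbf f$-summand of each block;
- unchanged on pairs of $\mathbf e$-summands, including those from different blocks;
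- $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on each pair of correction curves $2v_l,2w_l$;
- zero everywhere else.

The $\mathbf e$- and $\mathbf f$-summands together carry a form $\left(\begin{smallmatrix}\Xi_{\mathbf{ee}}&\Theta^*\\ \Theta&0\end{smallmatrix}\right)$. Its bordered determinant is a unit, and its inverse has zero $(\mathbf e,\mathbf e)$-block. Also, $\iota$ vanishes on the $\mathbf f$-summands. So these summands contribute nothing to $\iota\,\Xi^{-1}\iota^*$.

The summands $\mathcal K'\otimes E$ contribute $M_1$, and the correction curves contribute (5.5). With the determinant bordered by the rows $\partial'$, we obtain
$$\iota\,\Xi^{-1}\iota^*=M,\qquad\det\Xi\doteq G:=\prod_{i<j<k}g(t_jt_k)^8.$$
The polynomial $G$ does not depend on $\omega$, and $G(1)=1$.

Since $M_H=\iota_H\Xi^{-1}\iota_H^*$ is invertible, $P$ has full rank. Taking Schur complements gives
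$$\det\begin{pmatrix}\Xi+\iota_W^*L\iota_W&\iota_H^*\\ \iota_H&0\end{pmatrix}\doteq G\,\det M_H\,\det(1+SL).$$
By (5.8), $\det_PB$ is this determinant times $\prod_h(t_h-1)^2$, up to a unit. Lemma 10 and (5.6) now show that $\tau(Y_C)$ is (5.1).

**Step 6: the link lies in $S^3$.** Fill in the boundary tori of $Y$, obtaining a connected sum of 3-tori that contains the link. The block curves form a basis of its first integral homology. So surgery on them gives a homology sphere.

This surgery does not change linking numbers between null-homologous curves. Indeed, their spanning surfaces can be made to miss the block curves by adding closed surfaces and tubing.

The correction curves are integrally null-homologous in $F$, since $\mathcal K\subset IR^m$. So they have zero linking number with the link. Their own linking matrix is their block of $X$ evaluated at $t=1$, which is a sum of hyperbolic planes.

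Thus $Y_C$ is the exterior of a link in a homology sphere. This link has the required linking numbers, and $\rho$ is the abelianization. By (F4), its Alexander polynomial is (5.1).

Finally, use (F5). For each surgery knot, shrink a Seifert surface to a disc with bands that misses the link. Pass the bands across the link until their cores have zero linking number with every component. The surface then lifts to the cover. Lemma 10, with $r=0$ and $B=(\pm1)$, shows that the surgery preserves the polynomial. It also preserves the linking numbers. ∎

## 6. Undecidability with prescribed linking numbers

Let $D$ be infinite and recursively enumerable. Take the rich systems of Proposition 3, and $W,H$ as in Section 4. For **every** $n$, define $\Phi_n$ by formula (5.1), with
$$\det M_H:=(8x_0)^{2N}\prod_{h\in H}(1+t_h^{-1})(1+t_h),\qquad S_{ij}:=8(1+t_i^{-1})(1+t_j)\,S^q_{ij}(x).$$
Then $\Phi_n\ne0$. It is a polynomial in $n$ with coefficients in $R[s^{\pm1},(s-1)^{-1},x_0^{-1}]$.

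For $n\in D$, Lemma 4 and Theorem 6 show that $\Phi_n$ is the polynomial of a link with
$$l_s=\prod_{i\in W}t_i,\qquad l_i=s\ \ (i\in W),\qquad l_h=1\ \ (h\in H).\tag{6.1}$$
Since $D$ is infinite, interpolation shows that the coefficients of the powers of $n$ are Laurent polynomials over $\mathbb Q$. By Gauss's lemma they are integral.

**Proposition 11.** *Suppose $\Phi_n$ is the polynomial of a link whose monomials $l_i$ agree with (6.1), each up to inversion. Then $n\in D$.*

*Proof.* The sublink indexed by $W\cup H$ has zero linking numbers. Let $\omega$ be its triple linking form. Let $W'$ be $\{0\}$ or $\{0,r,r'\}$. We use (F2) to compute the polynomial of the sublink indexed by $W'\cup H$.

First set $t_i=1$ for $i\in W\setminus W'$, and divide by $(s-1)^{|W|-|W'|}$. By Theorem 6(a), $S$ and $\Omega$ may now be replaced by $S_{W'}$ and $\Omega_{W'}$. Put $\delta=(t_i-1)_{i\in W'}$. We have $\delta S_{W'}=0=S_{W'}\delta^*$. So $S_{W'}$ is singular, and
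$$\operatorname{adj}S_{W'}=\frac{\det S_{W'\setminus0}}{(t_0-1)(t_0^{-1}-1)}\;\delta^*\delta.$$

Next set $s=1$, and divide by $\prod_{i\in W'}t_i-1$. At $s=1$, the expression
$$(s-1)^{|W'|-1}\det\Big(1+\frac{s+1}{2(s-1)}S_{W'}\Omega_{W'}\Big)$$
has the value $\operatorname{tr}\operatorname{adj}(S_{W'}\Omega_{W'})$. Hence
$$\Delta_{W'\cup H}\doteq G\prod_{h\in H}(t_h-1)\cdot\frac{\det M_H\,\det S_{W'\setminus0}}{(t_0-1)^2}\cdot\frac{\delta\,(\operatorname{adj}\Omega_{W'})\,\delta^*}{\prod_{i\in W'}t_i-1}.$$

By Theorem 6(a), the last fraction has lowest-order term $\pm\prod_{i\in W'}y_i$. The lowest-order terms of $G$, $\det M_H$ and $S_{rr'}$ are respectively
$$1,\qquad(64y_0)^{2N},\qquad-64\,q_{rr'}(z)/y_0.$$
If $q_{rr'}=0$, the sublink polynomial is zero.

Comparison with (F3), for $p=0$, gives the two identities of Lemma 5 up to sign. The signs are positive, since the determinants are squares. So the $n$-th system has a weak solution, and $n\in D$. ∎

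## 7. Proof of Theorem 1

Rename the variables of $\Phi_n$, including $s$, as $t_1,\dots,t_k$. Put $\Lambda_i=t_il_i$, with $l_i$ as in (6.1). These monomials are primitive and pairwise distinct up to inversion. So the $\Lambda_i-1$ are pairwise non-associate primes.

The degrees of $\Phi_n$ are bounded independently of $n$. Hence there is a uniform bound $b$ on the number of its irreducible factors having at least two terms, counted with multiplicity. Choose integers with
$$m_1>b,\qquad m_{i+1}>m_i+b.$$
Every sufficiently large $\mu$ equals $\sum_i(m_i+1)$ for some such choice.

Take $\mu$ variables $t_{i,\alpha}$, for $0\le\alpha\le m_i$. Put $T_i=\prod_\alpha t_{i,\alpha}$, and define
$$\Psi(n)=\Phi_n(T)\prod_{i=1}^k\big(\Lambda_i(T)-1\big)^{m_i}.$$

**Suppose $n\in D$.** Take a link realizing $\Phi_n$ and (6.1). Replace each $K_i$ by $m_i+1$ parallel copies with framing $1$. This glues to the exterior the product of a circle with a disc having $m_i+1$ holes. The circle has class $\Lambda_i(T)$. By (F4), the new link has polynomial $\Psi(n)$.

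**Suppose a link $L$ has polynomial $\Psi(n)$.** Setting one variable $t_{i,\alpha}$ equal to 1 leaves a nonzero Laurent polynomial in $T_i/t_{i,\alpha}$ and the $T_j$ with $j\ne i$. By (F2), it is divisible by $l_{i,\alpha}-1$. So $l_{i,\alpha}\ne1$. By comparing Newton polytopes, $l_{i,\alpha}$ lies in the subgroup generated by those monomials, since that subgroup is a direct summand.

Thus the linking number of distinct components $K_{i,\alpha}$ and $K_{j,\beta}$ is independent of $\beta$. By symmetry it is also independent of $\alpha$. Call it $\ell_{ij}$, allowing $i=j$, and put $\Lambda_i'=\prod_jt_j^{\ell_{ij}}\ne1$.

Use (F2) repeatedly to delete all components with $\alpha>0$. The remaining link $L_0$ satisfies
$$\Delta_{L_0}\prod_i(\Lambda_i'-1)^{m_i}\doteq\Phi_n\prod_i(\Lambda_i-1)^{m_i}.\tag{7.1}$$

Every irreducible factor of $\Lambda_i'-1$ has multiplicity greater than $b$ in (7.1). So it is one of the $\Lambda_j-1$, and in particular it vanishes at $(1,\dots,1)$. It follows that $\Lambda_i'$ is primitive, and $\Lambda_i'=\Lambda_{j(i)}^{\pm1}$ for some $j(i)$. Comparing multiplicities gives, for every $j$,
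$$\sum_{i:\,j(i)=j}m_i\le m_j+b.$$
By the choice of the $m_i$, this forces $j(i)\ge i$. Descending induction then gives $j(i)=i$.

So the monomials $l_i$ of $L_0$ agree with (6.1) up to inversion, and (7.1) gives $\Delta_{L_0}\doteq\Phi_n$. By Proposition 11, $n\in D$. ∎

The last paragraph of the proof of Theorem 6 moves any link with nonzero polynomial from a homology sphere to $S^3$, without changing the polynomial. So Theorem 1 also holds for links in integral homology spheres.
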